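# Guaranteed Relaxation of Continuous-Time Worm Monte Carlo for Interacting Lattice Bosons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the relaxation time of a continuous-time worm algorithm for the repulsive Bose–Hubbard model in terms of the model's own Green's function. The bound holds on every lattice, at every temperature and for arbitrary disorder, with no Trotter error and no occupation cutoff. At bounded density, $O(V^2)$ local updates always suffice, where $V$ is the spacetime volume, and this power is optimal. With a suitable weight for the worm ends, the bound becomes $V$ times the bubble diagram. For three-dimensional hard-core bosons near a superfluid–Mott transition, this gives $O(V\ln V)$ updates as long as the susceptibility is $O(\sqrt{V\ln V})$. An explicit weight with no adjustable parameters gives $O(V\ln^3V)$.

## I. INTRODUCTION

The worm algorithm of Prokof'ev, Svistunov and Tupitsyn [1] is the standard method for simulating lattice bosons. It has no systematic error, and it changes particle and winding numbers by local updates. Exactness, however, does not say how long a run must be. Reference [1] expressed the hope that worm updates remove or soften critical slowing down, and their efficiency is well documented numerically [2]. The available convergence theorems for worldline methods each have some of the following limitations:

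a) restriction to special geometries or temperatures;

b) reliance on a Trotter break-up, so that the cost grows as a power of the inverse error;

c) restriction to spin 1/2, which excludes soft-core bosons;

d) very high powers of the system size;

e) no dependence on the physical state, and hence little information about critical slowing down.

Crosson and Harrow [3] proved rapid mixing for chains at inverse temperatures logarithmic in the size, which is limitation (a). Bravyi and Gosset [4] gave a polynomial algorithm for XY ferromagnets on any graph. The closest result is that of Rayudu and Takahashi [5]. For a Trotterized worm algorithm on $n$ XY spins with Trotter error $\epsilon$, they proved a mixing time $\tilde O(n^{16}\beta^8\epsilon^{-4})$, and they named the Bose–Hubbard model as an open case. Limitations (b)–(e) apply to both works.

Recent algorithms for common bases of matroids [6] reach further spin models, but they are not worm algorithms and are subject to (d) and (e). For a quantum Gibbs sampler of the full Bose–Hubbard model, the known gap bound is exponentially small [7]. The worm algorithm for the classical Ising model is known to mix in polynomial time [8].

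We remove all five limitations for the Hamiltonian

$$H=-\sum_{i\ne j}t_{ij}a_i^\dagger a_j+E(n),\qquad E(n)=\sum_i\Big[\frac{U_i}{2}n_i(n_i-1)-\mu_in_i\Big]. \tag{1.1}$$

Here $t_{ij}=t_{ji}\ge0$ defines a connected graph on $N_s$ sites, $0\le U_i\le\infty$, and the $\mu_i$ are arbitrary. The partition function $Z$ and the densities $\rho_i$ are assumed finite.

Our algorithm is a variant of that of Ref. [1]. It uses the freedom, noted there, to give the worm ends $u,v$ an arbitrary weight $Q(u,v)$. The main result, Eq. (3.5), bounds the relaxation time for every $Q$. Up to a local maximization, the best choice in this bound is $Q(u,v)=G(v,u)$, and the number of updates is then at most of the order of

$$\sum_{u,v}G(u,v)\,G(v,u),$$

where the sum runs over spacetime cells.

The proof builds on several known ideas. Unwinding the difference of two configurations is due to Jerrum and Sinclair, and doing so with random pairings is due to McQuillan [9]. Routing one loop at a time from a random starting point is in the spirit of the transport flows of Ref. [10]. Our two-replica representation is a bosonic counterpart of the colored loops of van Engelenburg and Lis [11] and of the loop representations of quantum spins [12].

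Section II develops this representation. Section III defines the updates and states the bound, which is proved in Section IV. Section V gives its consequences, and Section VI its limits. Appendix A contains two estimates of the Green's function.

## II. GENERAL PRINCIPLES

Call a site *hard* if $U_i=\infty$ and *soft* otherwise. Imaginary time runs upward on a circle of length $\beta$. A worldline consists of vertical strands and of kinks. A kink leads from a *departure point* $(i,\tau)$ to an *arrival point* $(j,\tau)$. When several strands share a site, we keep track of which continues into which.

For bookkeeping, number the $N$ strands present at a fixed generic time. The Feynman–Kac weight of a configuration $X$ is [13]

$$w(dX)=\frac1{N!}\,e^{-\int_0^\beta E(n^X(\tau))\,d\tau}\prod_{\rm kinks}t_{ij}\,d\tau . \tag{2.1}$$

Closed configurations have total weight $Z$, and we write $\pi_0=w/Z$ for their distribution. Configurations with one open line, from a *tail* $x$ to a *head* $y$, have total weight $ZG(x,y)$, where $G(x,y)=\langle T_\tau\,a(y)a^\dagger(x)\rangle$. For $x=y$ we allow the open line to be a single point, so that $G(x,x)=1+\rho_i$.

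Fix a number $g\ge1+\max_i\rho_i$. Then

$$G(x,y)\le g. \tag{2.2}$$

Indeed, the spectral representation shows that $\langle a_i(\tau)a_j^\dagger\rangle$ is a positive semidefinite matrix whose diagonal entries are convex on $0\le\tau\le\beta$.

Now superpose a red configuration $X$ and a blue configuration $Y$. For every red–blue pair of strands on a soft site $i$, place *contacts* by a Poisson process of rate $U_i$. We call the result a *diagram*. The Poisson normalization $\exp(-\int\sum_iU_in_i^Xn_i^Y\,d\tau)$ is exactly the cross term of the interaction. With the strands numbered jointly, a diagram therefore has weight

$$\frac1{N!}\,e^{-\int E'(n^X+n^Y)\,d\tau}\prod_{\rm kinks}t_{ij}\,d\tau\prod_{\rm contacts}U_i\,d\tau , \tag{2.3}$$

where $E'$ is $E$ without the interaction on hard sites. A hard site carries at most one strand of each color. Apart from this constraint, *the weight does not depend on the colors*.

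We decompose the diagram into curves. At each contact, cut both strands. Join the two lower legs into a *peak* and the two upper legs into a *valley*.

On a hard site, set aside every maximal interval of double occupancy. Join the two legs entering it into a peak and the two legs leaving it into a valley. One leg of each pair is a kink, or else the end of an open line, which counts as a leg of zero length.

Along a curve, the color and the vertical direction change together, at peaks and valleys. To *recolor* a curve, exchange red and blue on it. Then rejoin the legs by color across all contacts and set-aside intervals. This gives another allowed diagram with the same curves and the same weight (2.3). Two inequalities follow.

First, let $X,Y$ be independent samples from $\pi_0$, and let $X^\ell$ be the red configuration after the curve $\ell$ is recolored. For any bounded $f$,

$${\rm Var}_{\pi_0}f=\tfrac12\,\mathbb E\,[f(X)-f(Y)]^2\le\tfrac12\,\mathbb E\sum_\ell[f(X)-f(X^\ell)]^2 . \tag{2.4}$$

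To prove this, recolor the curves according to independent fair signs $\varepsilon_\ell$, which preserves the law of the diagram. Let $\Phi(\varepsilon)$ be the value of $f$ on the red configuration. Recoloring all curves exchanges the replicas, so the value on the blue configuration is $\Phi(-\varepsilon)$. Expand $\Phi=\sum_I\hat\Phi_I\prod_{\ell\in I}\varepsilon_\ell$. Averaged over the signs, the two sides of the inequality are $2\sum_{|I|\,\rm odd}\hat\Phi_I^2$ and $2\sum_I|I|\hat\Phi_I^2$.

Second, let $ZG_k$ be the weight of configurations with $k$ open lines, leading from $x_1,\dots,x_k$ to $y_1,\dots,y_k$ in any order. Coinciding ends are separated infinitesimally, with heads below tails. Then an analogue of Newman's Gaussian inequality [14] holds:

$$G_k\le\sum_{{\rm permutations}\ p}\ \prod_{l=1}^kG(x_l,y_{p(l)}). \tag{2.5}$$

To see this, take the configuration to be red and add a closed blue one. The curve from $x_1$ runs up on red and down on blue, so it can end only at some $y_l$. Recoloring it transfers the ends $x_1,y_l$ to the blue replica. This map is injective and preserves weight. Hence $G_k\le\sum_lG(x_1,y_l)\,G_{k-1}$, with $x_1,y_l$ omitted from $G_{k-1}$, and induction gives (2.5).

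## III. UPDATE PROCEDURES

### A. Extended configuration space

Let $D=\max_i\sum_jt_{ij}$, and let $U$ be the largest finite $U_i$, or zero if there is none. Put $h=\beta/M$, where $M\ge2$ is the smallest integer such that

$$g\,(D+U)\,h\le1 . \tag{3.1}$$

We call the multiples of $h$ *checkpoints*. They divide spacetime into $V=MN_s$ cells. Checkpoints only limit the length of a move. Kinks occur at arbitrary times, and no approximation is involved.

Let $m$ be the measure that gives each site the density $d\tau/h$ and a unit mass at each checkpoint. For the tail $u=(i,\tau)$ and the head $v=(j,\tau')$, define

$$\nu(du,dv)=m(du)\,m(dv)+\Big(\frac{\delta_{ij}}h+t_{ij}\Big)\,\delta(\tau-\tau')\,d\tau\,d\tau' . \tag{3.2}$$

For a bounded positive function $Q$, give open configurations the measure $\pi_1=Q\,\nu\,w/Z$. Its total mass is

$$W=\int Q(u,v)\,G(u,v)\,\nu(du,dv).$$

The simulation is a jump process in Monte Carlo time, reversible with respect to $\pi_0+\pi_1$.

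### B. Creation and annihilation of the worm

A closed configuration opens in three ways:

- A point line is inserted at $u$, at rate $Q(u,u)\,m(du)$.
- Each strand is cut at $u$, at rate $Q(u,u)\,m(du)$.
- Each kink, leading from $v$ to $u$, is deleted at rate $Q(u,v)$.

The inverse operation is performed at unit rate whenever it is possible. That is the case when $u=v$, or when the ends lie on neighboring sites at the same non-checkpoint time. Detailed balance follows directly from (2.1) and (3.2).

### C. Motion of the head

An open configuration attempts a move at unit rate. The move begins in one of three ways, each chosen with probability 1/3.

- *Retraction.* The head moves down and erases its line. If it reaches a kink, it deletes the kink, passes to the departure point, and halts.
- *Extension.* The head moves up and prolongs its line. It collides at rate $U_i$ with each strand already on its site. On a hard site it collides as soon as such a strand is present. At a collision, the open line is joined to the upper part of that strand. The lower part acquires the head, and the move continues as a retraction.
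- *Jump.* A kink $i\to j$ is appended at the head, with $j$ chosen with probability $t_{ij}/\sum_lt_{il}$. The move continues as an extension. This option is void if the head is at a checkpoint or at the time of the tail.

A moving head halts at rate $1/h$ per unit of imaginary time, and it always halts on reaching a checkpoint. If it reaches the time of the tail on the tail's site or a neighboring one, it halts with probability 1/2. This probability becomes 1 if the line has shrunk to a point, or if the head has met the tail on a hard site.

These rules define a proposal distribution $q(X,d\sigma)$ for the move $\sigma:X\to X'$. If $\bar\sigma$ is the reversed move, we accept with probability

$$\min\Big\{1,\ \frac{\pi_1(dX')\,q(X',d\bar\sigma)}{\pi_1(dX)\,q(X,d\sigma)}\Big\}. \tag{3.3}$$

As in Ref. [1], this is a ratio of explicit densities, and it involves only a bounded number of cells. The equilibrium flux of a move is the smaller of the numerator and the denominator [15]. Related moves appear in Refs. [16].

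### D. The relaxation time

Let a clock run only while the configuration is closed. On this clock, the closed configurations form a reversible process with stationary law $\pi_0$. Let $\gamma$ be its spectral gap, and let $\mathcal A$ be the equilibrium number of attempted updates of all kinds per unit of clock time. Moves, annihilations and creations each contribute at most $W$, so $\mathcal A\le3W$.

The relaxation time, counted in local updates, is $T_{\rm rel}=\mathcal A/\gamma$. An equilibrium run of fixed clock duration that uses $T$ updates on average estimates $\langle f\rangle$ with variance at most $2T_{\rm rel}\,{\rm Var}f/T$. This covers every square-integrable function of closed configurations, including the energy, winding numbers and density correlations.

Finally, define

$$\bar G(u,v)=\sup G(x,y), \tag{3.4}$$

where $x$ ranges over points within two bonds and a time $h$ of $v$, and $y$ over points within one bond of $u$ at the time of $u$. Throughout, $C$ denotes absolute constants.

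**Main result.** *For every Hamiltonian (1.1), every $\beta$ and every $Q$,*

$$\gamma\ge\frac1{C\kappa},\qquad T_{\rm rel}\le C\kappa\int Q\,G\,d\nu,\qquad\text{where }\ \kappa=\sup_{u,v}\frac{\bar G(u,v)}{Q(u,v)} . \tag{3.5}$$

## IV. DERIVATION OF THE BOUND

We carry out each recoloring in (2.4) by worm updates. We then compare the use made of each update with its equilibrium flux.

### A. Recoloring a curve with the worm

Take a diagram of two closed replicas. Orient every curve upward on blue and downward on red. An *event* is a kink, a contact, or a crossing of a checkpoint by a curve. Each event supplies one *start* and one *stop*:

| Event | Start | Stop |
|---|---|---|
| crossing | the crossing | the crossing |
| kink | arrival point | departure point |
| contact | peak | valley |

Let $\ell$ contain $n_\ell$ starts. Every peak lies at a start, and a curve without peaks crosses a checkpoint, so $n_\ell\ge1$. Peaks and valleys alternate, so $\ell$ has at most $n_\ell$ valleys and at most $2n_\ell$ stops.

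Choose a start $S$ and recolor $\ell$ progressively from $S$. When a stop $P$ is reached, the red lines form an open configuration $X_P$ with tail at $S$ and head at $P$. A kink that supplies $S$ or $P$ is blue at this stage. If $S$ or $P$ borders a set-aside interval, the red strand of that interval carries the corresponding end. If $P$ is the valley of the contact at $S$, the open line is a point.

The sequence of states begins with a creation:

- If $\ell$ leaves $S$ upward, we insert a point line at $S$.
- If it leaves downward, we cut $X$ at $S$.
- If it leaves through a red kink, we delete the kink, which gives the first $X_P$.

In the first two cases we label the resulting state by $P=S$. The sequence ends with the inverse of the creation defined in the same way for the recolored curve.

Consecutive open states differ by one move of Section III C. On leaving a stop, the curve goes down, goes up, or crosses a blue kink and goes up. Going up, it reaches a stop or turns at a peak, which is a collision. Going down, it proceeds no further than the first valley, checkpoint or red kink. On hard sites either vertical part may have zero length. The last move ends at the time of the tail, on its site or a neighboring one.

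Thus $X$ is joined to $X^\ell$ by at most $2n_\ell+3\le5n_\ell$ updates. Apply the Cauchy–Schwarz inequality and average over the $n_\ell$ starts. The length of the curve cancels:

$$[f(X)-f(X^\ell)]^2\le5\sum_{S\in\ell}\ \sum_{\rm updates}(\Delta f)^2 .$$

Here $f$ is any bounded function on the extended space. Let $F$ be the measure on updates that counts their expected uses, summed over all starts of the diagram. By (2.4),

$${\rm Var}_{\pi_0}f\le\tfrac52\int(\Delta f)^2\,dF . \tag{4.1}$$

Starts and stops do not depend on colors. Recoloring $\ell$ preserves the weight of the diagram and reverses the orientation of $\ell$, so it reverses the sequence of states. Therefore *$F$ is invariant under reversal of updates*.

### B. The load on one update

We claim that, for moves of the head,

$$F(dX,d\sigma)\le C\,\bar G(u,v)\,\nu(du,dv)\,\frac{w(dX)}Z\,q(X,d\sigma). \tag{4.2}$$

Consider the move from $P$ to the next point $P'$ of the sequence. Suppose first that $S$ and $P$ belong to different events.

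Recolor the arc from $S$ to $P$. Remove the events of $S$ and $P$, cutting all their blue legs. Do the same at $P'$ if it belongs to a blue kink or a contact other than the event of $S$. The table lists the weight factor removed and the ends left in the blue replica, with $a^\dagger$ for a tail and $a$ for a head.

| Event | Factor | Ends from $S$ | Ends from $P$ | Ends from $P'$ |
|---|---|---|---|---|
| crossing | $1$ | $a$ | $a^\dagger$ | none |
| blue kink | $t_{ij}\,d\tau$ | $a$ | $a^\dagger$ | $a^\dagger,a$ |
| contact | $U_i\,d\tau$ | $a^\dagger,a,a$ | $a^\dagger,a^\dagger,a$ | $a^\dagger,a$ |

What remains is $X_P$, a blue configuration $Y'$ with $k\le4$ open lines, and the other contacts. Label the ends by the legs from which they came. The original diagram and the points $S,P$ can then be reconstructed.

By (2.3), the probability of the original diagram is the product of three quantities: $Z^{-2}w(dX_P)\,w(dY')$, the removed factors, and the Poisson law of the other contacts given $X_P$ and $Y'$. We now sum at fixed $X_P$ and $\sigma$.

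*The other contacts.* If the move follows a blue strand upward, the first contact on that strand has exactly the collision law of Section III C. We keep this probability and drop all other conditions on the contacts and on $Y'$. On a hard site the collision is determined by $X_P$, as it is in the proposal.

*The blue replica.* The sum over $Y'$ is at most $ZG_k$. The ends from $P$ and $P'$ include one more tail than heads. So every term of (2.5) has a factor leading from one of these tails to a head from $S$. This factor is at most $\bar G(u,v)$, and (2.2) bounds the others:

$$G_k\le24\,g^{k-1}\,\bar G(u,v). \tag{4.3}$$

*The removed events.* Each of the $k-1$ extra lines comes from a contact at $S$, a contact at $P$, or an event removed at $P'$. Attach its factor $g$ to that event and use (3.1).

- The events at $S$ contribute unit masses at checkpoints and at most $(D+gU)\,d\tau$ elsewhere. The total is at most $m(du)$.
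- The events at $P$ likewise contribute at most $m(dv)$. If the move begins with a jump $i\to j$, they contribute only $t_{ij}\,d\tau\le(t_{ij}/\sum_lt_{il})\,m(dv)$.
- An event removed at $P'$ contributes at most $g(D+U)\,d\tau'\le d\tau'/h$. Otherwise the move ends at a checkpoint, at a kink of $X_P$ or at the time of the tail, and the factor is 1.

The jump, collision and halting factors just found also occur in $q$. The remaining factors in $q$ are 1/3 for the choice of beginning, at least $e^{-2}$ for not halting during a time at most $2h$, and at least 1/4 for the at most two arrivals at the time of the tail. This proves (4.2) for these contributions.

Now let $S$ and $P$ belong to the same event. Remove it once and cut its blue legs. Apart from the pair of ends from $P'$, the blue replica then has at most one open line for a crossing or a kink, and at most two for a contact.

If there is such a line, the factor in (2.5) that ends at one of these heads is at most $\bar G(u,v)$. If there is none, we use $\bar G(u,v)\ge G(u,u)\ge1$. A crossing contributes a unit mass of $m\otimes m$. Kinks and contacts contribute at most $(D+U+gU)\,d\tau\le2\,d\tau/h$ for $u=v$, and $t_{ij}\,d\tau$ for ends on neighboring sites. This is at most twice the second term of (3.2). The other sums are unchanged, so (4.2) is proved.

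The last computation, with $P'$ omitted, also bounds the load on creations. It is at most $C\bar G\,\nu\,w/Z$, as a measure on the open configurations they produce.

### C. The spectral gap

By (4.2), $F\le C\kappa\,\pi_1q$ on moves. Since $F$ is invariant under reversal, it also obeys the reversed inequality. It is therefore at most $C\kappa$ times the equilibrium flux given by (3.3). The same holds for creations and annihilations, whose flux is $\pi_1$. Hence (4.1) becomes

$${\rm Var}_{\pi_0}f\le C\kappa\,\mathcal E(f), \tag{4.4}$$

where the Dirichlet form $\mathcal E(f)$ is half the integral of $(\Delta f)^2$ against the equilibrium flux.

Given $f$ on closed configurations, extend it to open ones as its expected value at the next annihilation. Open configurations that never close exchange no flux with the rest, and we set $f=0$ on them. The generator applied to this extension vanishes on open configurations, so $\mathcal E(f)$ equals the Dirichlet form of the clocked process. Thus (4.4) gives $\gamma\ge1/(C\kappa)$. Together with $\mathcal A\le3W$, this proves (3.5).

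## V. ILLUSTRATIVE RESULTS

### A. Arbitrary lattices

For the unweighted worm, $Q=1$, we have $\kappa\le g$. The total mass of $\nu$ is at most $5V^2$, so

$$T_{\rm rel}\le Cg\int G\,d\nu\le Cg^2V^2 . \tag{5.1}$$

The potentials $\mu_i$ enter the last bound only through $g$, and for hard-core bosons one may take $g=2$. At bounded density, the first inequality gives $T_{\rm rel}=O(V)$ whenever $G$ is uniformly summable over spacetime cells.

The power 2 is optimal, by an argument like that of Li and Sokal [17]. Let $f$ be the total length of the worldlines divided by $h$. An update changes $f$ by at most 1, so its Dirichlet form on the accessible configurations is at most $\mathcal A/2$. On closed configurations $f=MN$. The variational principle gives, for every $Q$,

$$T_{\rm rel}\ge2M^2\,{\rm Var}\,N . \tag{5.2}$$

For the ideal gas, Wick's theorem turns the right side into $2h^{-2}\sum_{ij}\iint G(u,v)G(v,u)\,d\tau\,d\tau'$. In that case the bubble diagram is a lower bound as well.

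In particular, take the ideal gas on a three-dimensional torus with fixed hopping and $\beta\ge1$. Tune $\mu$ so that the lowest mode holds $N_s$ particles on average. Then $g$ is bounded and ${\rm Var}\,N\ge N_s^2$, so $T_{\rm rel}\ge2V^2$.

### B. Equilibration from the empty lattice

Suppose that $U_{\min}=\min_iU_i>0$, and put $\Delta=\max(0,D+\max_i\mu_i)$. One may then take

$$g=2+\frac{\Delta+1/\beta}{U_{\min}} . \tag{5.3}$$

Indeed, suppose the largest density $\rho$ exceeds 1 and is attained at site $i$, which must be soft. The convex function $\langle a_i(\tau)a_i^\dagger\rangle$ falls by 1 between $\tau=0$ and $\tau=\beta$. Its final slope $\langle a_i^\dagger[H,a_i]\rangle$ is therefore at least $-1/\beta$. This gives

$$U_i\,\rho(\rho-1)\le U_i\langle n_i(n_i-1)\rangle\le\Delta\rho+1/\beta,$$

and (5.3) follows. The same $g$ remains valid when all $\mu_i$ are lowered by $s\ge0$.

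At $s_0=\Delta+\beta^{-1}\ln(2N_s)$, comparison with the ideal gas gives $Z\le(1-1/(2N_s))^{-N_s}\le2$. The empty configuration thus has probability at least 1/2. Start there, and reduce $s$ to zero in $J=\lceil gN_s\beta s_0\rceil$ equal steps. In each step $\ln Z$ grows by at most 1, so each equilibrium law has density at most $e$ relative to the next.

Run each of the $J+1$ stages with $Q=1$ for a clock time $Cg\ln[(J+1)/\epsilon]$. A stage started from a law of density at most $e$ ends within $\epsilon/(J+1)$ of equilibrium in total variation. Its mean cost is at most $e$ times the equilibrium cost. Coupling the stages shows that the output is within $\epsilon$ of $\pi_0$. Outside an event of probability $\epsilon$, the mean number of updates is at most

$$C\,g^2V^2J\,\ln[(J+1)/\epsilon]. \tag{5.4}$$

For fixed local couplings and $\beta\ge1$, this is $\tilde O(N_s^3\beta^3)$. For the number-conserving models of Ref. [5], where all pairs of the $n$ spins may be coupled, it is $\tilde O(n^6\beta^3)$ in place of $\tilde O(n^{16}\beta^8\epsilon^{-4})$.

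### C. Critical slowing down

Take a $d$-dimensional torus of even side $L\ge4$, with nearest-neighbor hopping $t=1/2$ and $1\le\beta\le L$. We consider two models:

1. the homogeneous Bose–Hubbard model;
2. hard-core bosons with $\mu_i=\pm\lambda$ on the two sublattices.

For $d\ge3$, the second model has a proven condensed phase at small $\lambda$ and low temperature, and a proven Mott phase at large $\lambda$ [18]. Constants $c$ may depend on $d$ and on upper bounds for $g$, $U$ and $|\lambda|$.

Put $\phi_x=a_x+a_x^\dagger$. Its correlation function $\Gamma(x,\tau)=\langle\phi_x(\tau)\phi_0\rangle$ is translation invariant in both models. In the second, this follows by combining a unit shift with $a\leftrightarrow a^\dagger$. For $u\ne v$ we have $\Gamma(v-u)=G(u,v)+G(v,u)$, and $G\le2\Gamma$ everywhere. Define the susceptibility and the bubble by

$$\chi=\sum_x\int_0^\beta\Gamma\,d\tau,\qquad B=\sum_{\rm cells}\ \sup_{\rm cell}\Gamma^2 .$$

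The supremum in (3.4) involves a bounded number of cells. So (3.5) gives

$$T_{\rm rel}\le c\,VB\qquad\text{for }Q=\bar G. \tag{5.5}$$

This choice requires knowing $\bar G$ to within a constant factor. Almost the same bound can be reached with no such knowledge. Let $(x,\tau)$ be the separation of the worm ends, with distances measured on the torus, and set

$$Q_0(x,\tau)=\Big[(1+|\tau|)\prod_{l=1}^d(1+|x_l|)\Big]^{-1/2}. \tag{5.6}$$

Appendix A shows that $\Gamma\le c\sqrt B\,Q_0$, so $\kappa\le c\sqrt B$. The sum of $\sup Q_0^2$ over cells is at most $c(\ln L)^{d+1}$. By the Cauchy–Schwarz inequality, $W\le cV\sqrt B\,(\ln L)^{(d+1)/2}$. Therefore

$$T_{\rm rel}\le c\,VB\,(\ln L)^{(d+1)/2}\qquad\text{for }Q=Q_0. \tag{5.7}$$

For the second model at $\beta=L$, Appendix A also proves

$$B\le c\,\frac{\chi^2}V+c\times\begin{cases}1+\sqrt\chi,&d=2,\\ \ln(2+\chi),&d=3,\\ 1,&d\ge4.\end{cases} \tag{5.8}$$

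Combining these estimates gives the following bounds on the number of updates per cell.

| Dimension | Range of $\chi$ | $T_{\rm rel}/V$ for $Q=\bar G$ | $T_{\rm rel}/V$ for $Q=Q_0$ |
|---|---|---|---|
| $d=2$ | $O(L^2)$ | $O(L)$ | $O(L\ln^{3/2}L)$ |
| $d=3$ | $O(L^2\sqrt{\ln L})$ | $O(\ln L)$ | $O(\ln^3L)$ |
| $d\ge4$ | $O(L^{(d+1)/2})$ | $O(1)$ | $O(\ln^{(d+1)/2}L)$ |

Thus, with the weight $\bar G$, the susceptibility can diverge with no slowing down for $d\ge4$ and with at most logarithmic slowing down for $d=3$. The table uses no scaling hypothesis. Finite-size scaling predicts that the critical point itself lies in the stated ranges, but we do not prove this static statement.

For the homogeneous model, (5.5) and (5.7) convert any static bound into a dynamic one. For example, if $\Gamma\le c(1+r)^{-(d-1+\eta)}$ at spacetime distance $r$ when $\beta=L$, then $T_{\rm rel}/V\le L^{z+o(1)}$ with $z=\max(0,\,3-d-2\eta)$.

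## VI. CONCLUDING REMARKS

The bubble diagram appears for a simple reason. While one replica carries a worm from $u$ to $v$, the other carries one from $v$ to $u$. A worm position is therefore needed for relaxation only in proportion to $G(u,v)G(v,u)$. The weights in Section V C suppress long worms accordingly.

Our results concern the updates of Section III in the grand canonical ensemble, and observables of closed configurations. We have not bounded the variance of the histogram of worm ends. In a condensed phase our bound is of order $V^2$. The example in Section V A shows that any improvement there must make use of the interaction.

The restriction to on-site interactions cannot be dropped in general. Strong repulsion between neighboring sites encodes the maximum independent set problem, so a polynomial sampler for all such models would imply NP = RP.

## APPENDIX A: BOUNDS ON THE GREEN'S FUNCTION

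*Pointwise bound.* We adapt the folding proof of the Messager–Miracle-Solé inequality given in Ref. [11]. Let $0\le y_1\le L/2-2$, and let $\theta$ be the reflection in the planes $x_1=y_1+1$ and $x_1=y_1+1-L/2$. It is a symmetry of both models.

Fold the torus along these planes. Color the half containing $0$ and $y$ blue and the other half red. Construct curves as in Section II on the sites off the planes, ending a curve when it reaches a plane. Recoloring now moves pieces of worldline to the opposite half, and it still preserves the weight.

Put the tail at $(0,0)$ and the head at $(\theta y,\tau)$. The curve from the red head runs down on red and up on blue. It cannot end at the blue tail, so it ends on a plane. Recoloring it moves the head to $(y,\tau)$, and this map is injective. The same argument works with head and tail exchanged.

Hence $\Gamma$ does not increase when any $|x_l|$ is increased by 2 within $[0,L/2]$. It follows that

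$$\Gamma(x,\tau)^2\prod_l\frac{1+|x_l|}2\le\Sigma(\tau)\equiv\sum_y\Gamma(y,\tau)^2 .$$

Each spatial Fourier component of $\Gamma$ is a positive combination of exponentials in $\tau$. By Parseval's identity, $\Sigma$ is convex on $[0,\beta]$. It is also symmetric about $\beta/2$, so it is nonincreasing on $[0,\beta/2]$. On that interval,

$$(1+\lfloor\tau/h\rfloor)\,\Sigma(\tau)\le\sum_{0\le lh\le\tau}\Sigma(lh)\le B.$$

Since $h\le1$, the last two inequalities give $\Gamma\le2^{(d+1)/2}\sqrt B\,Q_0$.

*Infrared bound.* Let $\hat\Gamma(p,\omega)=\sum_x\int_0^\beta e^{-ipx+i\omega\tau}\,\Gamma\,d\tau$. For the second model and $p\ne0$, the bound on the Duhamel function in Section III of Ref. [18] reads

$$\hat\Gamma(p,0)\le\frac2{\sum_l(1-\cos p_l)} .$$

Put $\phi_p=L^{-d/2}\sum_xe^{ipx}\phi_x$. Since $\Gamma$ is even, its transform is real. In an eigenbasis of $H$,

$$\hat\Gamma(p,\omega)=\frac1Z\sum_{\alpha,\alpha'}|\langle\alpha'|\phi_p|\alpha\rangle|^2\,\frac{(e^{-\beta E_\alpha}-e^{-\beta E_{\alpha'}})(E_{\alpha'}-E_\alpha)}{(E_{\alpha'}-E_\alpha)^2+\omega^2},$$

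where degenerate terms at $\omega=0$ are read as limits. All terms are nonnegative. Therefore $0\le\hat\Gamma(p,\omega)\le\hat\Gamma(p,0)$ and

$$\omega^2\,\hat\Gamma(p,\omega)\le\langle[\phi_p^\dagger,[H,\phi_p]]\rangle\le c.$$

The last step holds because the double commutator is $L^{-d}$ times a sum of $O(L^d)$ bounded terms. Also $\hat\Gamma\le\chi$, since $\Gamma\ge0$. Writing $k=(p,\omega)$ with $p\in[-\pi,\pi]^d$, we obtain

$$\hat\Gamma(k)\le\min(\chi,\,c/|k|^2).$$

On each cell, $\sup\Gamma^2\le c\int[\Gamma^2+(\partial_\tau\Gamma)^2]\,d\tau$. For $\beta=L$, Parseval's identity then gives

$$B\le c\,L^{-(d+1)}\sum_k(1+\omega^2)\,\hat\Gamma(k)^2 .$$

The term $k=0$ contributes at most $c\chi^2/V$. The terms with $|\omega|>1$ contribute at most $cL^{-1}\sum_{|\omega|>1}\omega^{-2}\le c$. The remaining terms are bounded by

$$c\int_{|k|\le c}\min(\chi^2,|k|^{-4})\,d^{d+1}k .$$

Evaluating this integral gives (5.8).
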